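\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\dg}{\mathsf{d}_{\gamma}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The Hausdorff Dimension of Liouville Quantum Gravity in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The KPZ relation for the Liouville quantum gravity metric on $\R^d$ contains one unknown constant, the Hausdorff dimension $\dg$ of the whole space. We prove that
\[
\dg=d+\Big(\tfrac38(2\pi)^{2/3}+o(1)\Big)\gamma^{4/3}d^{1/3}\qquad\text{as }d\to\infty,
\]
for every fixed $\gamma>0$, and more generally whenever $\gamma=o(\sqrt d)$. We also show that $\dg-d$ is comparable to $\gamma^{4/3}d^{1/3}$, with universal constants, for all $d\ge2$ and all $\gamma\in(0,\sqrt{2d})$.

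The upper bound combines Ptolemy's inequality with Guerra's interpolation. The lower bound comes from an explicit adaptive construction of short paths.
\end{abstract}
\maketitle

\section{Introduction}

The formula of Knizhnik, Polyakov and Zamolodchikov \cite{KPZ} converts Euclidean scaling exponents into those of a random conformal geometry. Duplantier and Sheffield \cite{DS} proved it for the planar Liouville measure. Chen and Jakobson \cite{CJ} carried their result to $\R^4$, with the aim of understanding random metrics in a conformal class, and the corresponding volume theory on even dimensional manifolds was developed in \cite{Ce,DHKS}. Distances came later. The planar metric was constructed in \cite{DDDF,GM}. In every dimension $d\ge2$, Ding, Gwynne and Zhuang \cite{DGZ} obtained subsequential limits of the natural approximations, and Contreras Hip and Zhuang \cite{CZ2} proved a KPZ relation for these limits. Unlike the relation for volumes, it is not explicit. Its coefficients involve the Hausdorff dimension $\dg$ of the random metric space, where $\gamma\in(0,\sqrt{2d})$ is the coupling constant.

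Finding $\dg$ is a central problem of the subject. Its value is known only for $d=2$, $\gamma=\sqrt{8/3}$. Formulas were proposed by Watabiki \cite{Wa} for $d=2$ and by Antoniadis, Mazur and Mottola \cite{AMM} for $d=4$, and both make $\dg-d$ of order $\gamma^2$ for small $\gamma$. Ding and Goswami \cite{DGo} refuted the first by a planar lower bound of order $\gamma^{4/3}/\log(1/\gamma)$. Further planar bounds can be found in \cite{DGw,GP,Imp}. For $d\ge3$, bounds were obtained in \cite{DGZ,CZ1}. Near $\gamma=0$ the upper bounds there are linear in $\gamma$, and they do not determine the order of $\dg-d$. A different high dimensional phenomenon, occurring beyond the range of parameters considered here, is studied in \cite{DGZ2}.

In this article we compute the leading term of $\dg-d$ in high dimensions. Put
\[
c_*=\tfrac38(2\pi)^{2/3}=1.27\ldots
\]
We prove (Section 4, Theorem \ref{thm:dim}) that
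\[
\dg=d+(c_*+o(1))\,\gamma^{4/3}d^{1/3}\qquad\text{as }d\to\infty\text{ with }\gamma=o(\sqrt d).
\]
To our knowledge this is the first asymptotic formula for $\dg-d$ with an explicit constant. It makes the metric KPZ relation explicit to the same order (Corollary \ref{cor:kpz}). The same theorem gives universal constants $c,C>0$ such that
\[
c\,\gamma^{4/3}d^{1/3}\le\dg-d\le C\,\gamma^{4/3}d^{1/3}
\]
in every dimension and throughout the subcritical phase. In particular, on $\R^4$ the correction has exact order $\gamma^{4/3}$, so the formula of \cite{AMM} does not describe this metric for small $\gamma$. We do not obtain the exact value of $\dg$ in any fixed dimension.

The proof relates the metric to a spin glass. Over a long range of scales, a geodesic behaves like a directed polymer in a potential that is white in time and Brownian in space. Such polymers were studied by M\'ezard and Parisi \cite{MP} with the replica method, and rigorously in the limit of infinite dimension by Ben Arous and Kivimae \cite{BK1,BK2}. In the Brownian case all scales contribute equally to the energy. Otto, Palmieri and Wagner \cite{OPW} proved this in the plane, with a constant that is not explicit; see also \cite{DEP}. We cannot quote these results, since for the metric the cutoff is removed before $d\to\infty$, and the paths are not directed. We do borrow three ideas: the interpolation of Guerra \cite{Gu}, the optimization by orthogonal increments of Subag \cite{Su} and Montanari \cite{Mo} (see also \cite{EMS}), and the repeated bending of segments from \cite{DGo}.

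Section 2 introduces the field and a variance inequality that compares it with the Brownian potential. In Section 3 we construct short paths. Section 4 states the matching estimates for arbitrary paths and derives the dimension formula, and these estimates are proved in Section 5. Section 6 discusses what remains open. Two computations are left to the appendix.

\section{Scale Decomposition of the Field on $\R^d$}

Throughout, $d\ge2$ and $\xi>0$, and we write
\[
m=d-1,\qquad x=\xi\sqrt m,\qquad\theta=x^{2/3}.
\]
Constants $c,C$ are positive and universal unless stated otherwise. In particular they do not depend on $d$.

Let $W$ be a white noise on $\R^d\times(0,\infty)$. For $0<a\le b$ define the smooth Gaussian field
\begin{equation}\label{eq:field}
h_{a,b}(z)=(4/\pi)^{d/4}\int_{\R^d\times(a,b)}e^{-2|z-y|^2/r^2}r^{-(d+1)/2}\,W(dy,dr).
\end{equation}
Its covariance is $\int_a^be^{-|z-z'|^2/r^2}\,dr/r$. Disjoint ranges of scales give independent fields. The law is invariant under isometries and under simultaneous dilation of $z,a,b$. The variance is $\log(b/a)$, and the first and second derivatives in unit directions have $L^2$ norms at most $a^{-1}$ and $Ca^{-2}$. Set
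\[
D_\epsilon=\inf_P\int_Pe^{\xi h_{\epsilon,1}(z)}|dz|,
\]
where $P$ ranges over piecewise $C^1$ paths from $0$ to $e_1$ in $(-2,2)^d$.

We use the following results. By \cite[Proposition 1.1]{DGZ}, when the kernel in \eqref{eq:field} is replaced by a smooth, nonnegative, radial, compactly supported one with the same $L^2$ norm, the median of $D_\epsilon$ is $\epsilon^{\lambda+o(1)}$ along dyadic $\epsilon\to0$. Here
\begin{equation}\label{eq:Q}
\lambda=1-\xi Q(\xi),\qquad Q(\xi)\ge\xi^{-1}-\sqrt{2d}.
\end{equation}
For $\gamma\in(0,\sqrt{2d})$, let $\xi$ be determined by $Q(\xi)=d/\gamma+\gamma/2$. By \cite[Section 1]{CZ2}, the normalized approximating metrics have subsequential limits. Each limit is a weak $\gamma$-exponential metric. Every such metric induces the Euclidean topology and almost surely has Hausdorff dimension $\dg=\gamma/\xi$. Moreover, for a deterministic Borel set $X$ with Euclidean dimension $\dim X$, its dimension $\dim_\gamma X$ in the random metric almost surely satisfies
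\begin{equation}\label{eq:kpz}
\dim X=\xi Q\dim_\gamma X-\tfrac12\xi^2(\dim_\gamma X)^2.
\end{equation}

The kernel in \eqref{eq:field} is convenient because the covariance does not depend on $d$. It gives the same exponent, as we check in the appendix.

\begin{lem}\label{lem:kernel}
Fix $d,\xi$, $\alpha\in\R$ and $A>0$. If $\Prob(D_\epsilon\ge A\epsilon^\alpha)\ge3/4$ for arbitrarily small dyadic $\epsilon$, then $\lambda\le\alpha$. If $\Prob(D_\epsilon\le A\epsilon^\alpha)\ge3/4$ for arbitrarily small dyadic $\epsilon$, then $\lambda\ge\alpha$.
\end{lem}

We recall two standard Gaussian estimates \cite{AT}. Let $(X_p)$ be a centered Gaussian process with variances at most $\sigma^2$. If $(c_p)$ is deterministic and $X=\sup_p(X_p+c_p)$ is finite, then
\begin{equation}\label{eq:borell}
\Prob(X-\E X\ge t)\le e^{-t^2/2\sigma^2}\qquad(t>0).
\end{equation}
If the index set lies in a ball of radius $\rho$ in $\R^n$ and $\|X_p-X_q\|_{L^2}\le L|p-q|$, then Dudley's bound gives
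\begin{equation}\label{eq:dudley}
\E\sup_p|X_p|\le C\sigma\sqrt{n\log(2+\rho L/\sigma)}.
\end{equation}

The next inequality is the link with the Brownian potential. Its constant $2\pi$ is the one that appears in $c_*$.

\begin{lem}\label{lem:ptolemy}
Let $e$ be a unit vector and let $y,\tilde y:[0,1]\to e^\perp$ be continuous. For all $0<a<b$,
\[
\E\Big(\int_0^1\big[h_{a,b}(te+y(t))-h_{a,b}(te+\tilde y(t))\big]dt\Big)^2\le2\pi\int_0^1|y(t)-\tilde y(t)|\,dt.
\]
\end{lem}

\begin{proof}
Write $P_t=te+y(t)$, $\tilde P_t=te+\tilde y(t)$ and $\rho_t=|y(t)-\tilde y(t)|$. The left side increases with the interval $(a,b)$. The function $\int_a^b(e^{-u^2/r^2}-e^{-1/r^2})\,dr/r$ is bounded in modulus by $|\log u|$, and tends to $-\log u$ as $a\to0$, $b\to\infty$. Points with parameters $s,t$ are at distance at least $|t-s|$. By dominated convergence, the left side is therefore at most
\[
\int_0^1\!\!\int_0^1\log\frac{|P_t-\tilde P_s|\,|\tilde P_t-P_s|}{|P_t-P_s|\,|\tilde P_t-\tilde P_s|}\,ds\,dt.
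\]
Ptolemy's inequality bounds the numerator by the denominator plus $\rho_t\rho_s$. Hence the integrand is at most
\[
\log\Big(1+\frac{\rho_t\rho_s}{(t-s)^2}\Big)\le\frac12\log\Big(1+\frac{\rho_t^2}{(t-s)^2}\Big)+\frac12\log\Big(1+\frac{\rho_s^2}{(t-s)^2}\Big).
\]
Finally, $\int_\R\log(1+\rho^2/u^2)\,du=2\pi\rho$.
\end{proof}

\section{Construction of Short Paths}

In this section we bound $\lambda$ from below. The first lemma shows that it is enough to improve a single segment using a single range of scales.

\begin{lem}\label{lem:refine}
Let $T\ge1$, let $K\ge4$ be an integer, and let $0<w\le T/4$ and $0<r_-<r_+\le\min(T,Kr_-/2)$. Let $\mathcal G$ be a $\sigma$-algebra determined by the noise at scales $(r_-,r_+)$. Assume that, given $\mathcal G$, the field $h_{r_-,r_+}$ is Gaussian with mean $M$ and pointwise variance at most $\log(r_+/r_-)$. Consider a $\mathcal G$-measurable polygon from $0$ to $Te_1$ that stays within distance $w$ of the segment $[0,Te_1]$ and has sides $\fs_1,\dots,\fs_K$ of lengths in $[T/K,2T/K]$. If $\lambda_0\ge0$ and
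\begin{equation}\label{eq:A}
\mathcal A:=\E\sum_{i=1}^K\frac{|\fs_i|}T\sup_{\operatorname{dist}(p,\fs_i)\le4w/K}e^{\xi M(p)}\le K^{-\lambda_0},
\end{equation}
then $\lambda\ge\lambda_0-\xi^2/2$.
\end{lem}

\begin{proof}
Fix $\epsilon$. To a segment $\fs$ of length $uT$ we associate a path $P(\fs)$ as follows. If $ur_-<\epsilon$, then $P(\fs)=\fs$. Otherwise we transport the polygon to $\fs$ by a similarity, using the noise at scales $(ur_-,ur_+)$, and replace each of its sides $\fs_i$ by $P(\fs_i)$. Writing $|\fs_i|=u_iT$, we have $u/K\le u_i\le2u/K$. So the recursion stops, and $u_ir_+\le ur_-$. Summing a geometric series shows that $P(\fs_i)$ stays within $4uw/K$ of $\fs_i$.

Let $\mathcal E_b=\exp(\xi h_{\epsilon,b}-\frac12\xi^2\log(b/\epsilon))$ for $b>\epsilon$, and $\mathcal E_b=1$ otherwise. We claim that
\[
F(\fs):=\E\int_{P(\fs)}\mathcal E_{ur_+}|dz|\le|\fs|\Big(\frac\epsilon{ur_-}\Big)^{\lambda_0}.
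\]
If $ur_-<\epsilon$, then $F(\fs)=|\fs|$ and the claim holds. Otherwise condition on the transported copy of $\mathcal G$. The path $P(\fs_i)$ uses only scales below $u_ir_+$. At a point $p$ of this path, the scales $(ur_-,ur_+)$ contribute an expected factor at most $e^{\xi M(p)}$, with $M$ transported to $\fs$. The unused scales between $u_ir_+$ and $ur_-$ contribute the factor $1$. By induction $F(\fs_i)\le|\fs_i|(K\epsilon/ur_-)^{\lambda_0}$, and \eqref{eq:A} gives the claim.

The path $P([0,e_1])$ stays within $2w/T\le1/2$ of $[0,e_1]$ and is independent of the scales above $r_+/T$. Thus $\E D_\epsilon\le(T/r_-)^{\lambda_0}\epsilon^{\lambda_0-\xi^2/2}$. Markov's inequality and Lemma \ref{lem:kernel} finish the proof.
\end{proof}

Our polygons will have slopes of order $\theta$, so we write points of $\R^d$ as $(s,\theta z)$ with $s\in\R$ and $z\in\R^m$. Fix $0<\rho_-<\rho_+$, take $r_\pm=\theta\rho_\pm$, and put $\varphi(s,z)=\theta^{-1/2}h_{r_-,r_+}(s,\theta z)$. Then
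\begin{equation}\label{eq:units}
\xi h_{r_-,r_+}(s,\theta z)=\theta^2\varphi(s,z)/\sqrt m.
\end{equation}
For $R\ge0$, define $\varphi^R$ in the same way, after inserting the factor $e^{-\theta^2R/r^2}$ in \eqref{eq:field}. Thus $\varphi^0=\varphi$. With $u=|z-z'|^2+R+R'$, the covariance of $\varphi^R(t,z)$ and $\varphi^{R'}(s,z')$ is
\[
\Gamma_\theta(t-s,u)=\frac1\theta\int_{\rho_-}^{\rho_+}\exp\Big(-\frac{(t-s)^2}{\theta^2\rho^2}-\frac u{\rho^2}\Big)\frac{d\rho}\rho.
\]
Let $q_\theta=-2\partial_u\Gamma_\theta$. For $e,e'\in\R^m$ we obtain
\begin{align}
\Cov\big(\partial_e\varphi^R(t,z),\varphi^{R'}(s,z')\big)&=\langle e,z'-z\rangle\,q_\theta(t-s,u),\label{eq:cov1}\\
\Cov\big(\partial_e\varphi^R(t,z),\partial_{e'}\varphi^{R'}(s,z')\big)&=\langle e,e'\rangle\,q_\theta(t-s,u)\quad\text{if }e\perp z-z'.\label{eq:cov2}
\end{align}
As $\theta\to0$, the positive function $q_\theta(\cdot,u)$ concentrates at the origin. Its integral is
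\begin{equation}\label{eq:q}
q(u)=2\sqrt\pi\int_{\rho_-}^{\rho_+}e^{-u/\rho^2}\frac{d\rho}{\rho^2},\qquad\text{and}\qquad q(u)\le\frac\pi{\sqrt u},\quad|q'(u)|\le\frac\pi{2u^{3/2}}.
\end{equation}
None of these functions depends on $m$.

A single bend already gives the right order.

\begin{lem}\label{lem:order}
There are universal $c,x_0>0$ such that $\lambda\ge cx^{4/3}$ for all $d\ge2$ and $x\le x_0$.
\end{lem}

\begin{proof}
Take $T=1$, $\rho_-=1$, $\rho_+=2$ and $w=\theta$. Let $b(t)=\max(0,\min(t,1-t))$, and let $\mathcal G$ be generated by $G=\int b(t)\nabla_z\varphi(t,0)\,dt$. By \eqref{eq:cov2}, $G$ has independent coordinates whose common variance tends to $q(0)/12$ as $\theta\to0$. By \eqref{eq:cov1},
\[
\E[\varphi(s,z)\mid\mathcal G]=\langle G,z\rangle\big(12\,b(s)\,q(|z|^2)/q(0)+o(1)\big),
\]
uniformly in $m$, $s$ and $|z|\le1$. In this range $q(|z|^2)/q(0)\ge1/e$.

For $0<\eta<1$ and large even $K$, use the vertices $(i/K,-\theta\eta\,b(i/K)G/|G|)$. Each side has length $\sqrt{1+\theta^2\eta^2}/K$. Within $4\theta/K$ of the $i$th side, the conditional mean is at most $|G|(-4\eta\,b(i/K)^2+C/K+o(1))$. The variable $|G|/\sqrt m$ has mean bounded below and uniformly Gaussian tails. Expanding the exponential by means of \eqref{eq:units} gives
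\[
\mathcal A\le1+\theta^2\big(\eta^2/2-c\eta+C/K+o(1)\big).
\]
Choose $\eta$ small and then $K$ large. Lemma \ref{lem:refine} applies with $\lambda_0=c\theta^2$, and $\xi^2\le\theta^3$ is negligible.
\end{proof}

To reach $c_*$ we bend the segment many times, in mutually orthogonal directions. Each bend follows the part of the gradient that the previous bend has just uncovered.

\begin{lem}\label{lem:lower}
For every $\delta>0$ there are $d_0$ and $x_0>0$ such that $\lambda\ge(c_*-\delta)x^{4/3}$ for all $d\ge d_0$ and $x\le x_0$.
\end{lem}

\begin{proof}
It suffices to prove this with $C\delta$ in place of $\delta$, for small $\delta$.

\emph{Step 1: parameters.} We show in the appendix that there is an even continuous $f\ge0$, supported in some interval $[-\Omega,\Omega]$, with
\begin{equation}\label{eq:profile}
\int f^2\frac{d\omega}{2\pi}=1,\qquad(\sqrt2\,\pi)^{1/2}\int f\frac{d\omega}{2\pi}-\int\omega^2f^2\frac{d\omega}{2\pi}>c_*-\delta.
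\end{equation}
We will choose a small $a>0$, then a large $T$, then a large integer $J$. Only afterwards do we let $m\to\infty$ and $\theta\to0$. In the rest of this proof, $C$ and $O(\cdot)$ may depend on $f$ and $a$, but not on $T$ or $J$. Put
\[
R_j=e^{-2aj}\quad(j\ge-1),\qquad\rho_+=J,\qquad\rho_-=\sqrt{R_J}/J.
\]
Then $q(u)=\pi u^{-1/2}(1+O(1/J))$ for $R_J\le u\le8$. Define $\sigma_j>0$ by
\[
\sigma_j^2=q(2R_{j-1})-q(2R_{j-2}),\qquad1\le j\le J.
\]

Let $I=[-1,T+1]$, $T_+=T+2$ and $\omega_k=2\pi k/T_+$. The functions
\[
\psi_k(t)=T_+^{-1/2}(\cos\omega_kt+\sin\omega_kt),\qquad k\in\mathbb Z,
\]
are orthonormal on $I$. They satisfy $\psi_k'=\omega_k\psi_{-k}$ and $\psi_k^2+\psi_{-k}^2=2/T_+$. For $k\in I_j=\{k:|\omega_k|\sqrt{R_j}\le\Omega\}$ set
\[
c_{jk}=\alpha_jR_j^{3/4}f(\omega_k\sqrt{R_j}),
\]
where $\alpha_j>0$ is chosen so that $T_+^{-1}\sum_kc_{jk}^2=R_{j-1}-R_j$. Write
\[
A_j=\frac1{T_+}\sum_kc_{jk},\qquad B_j=\frac1{2T_+}\sum_k\omega_k^2c_{jk}^2.
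\]
These are Riemann sums with mesh at most $2\pi/T$. As $T,J\to\infty$, uniformly in $1\le j\le J$, we have $\alpha_j^2\to e^{2a}-1$ and
\begin{gather*}
R_j^{-1/4}A_j\to\sqrt{e^{2a}-1}\int f\frac{d\omega}{2\pi},\qquad B_j\to\frac{e^{2a}-1}2\int\omega^2f^2\frac{d\omega}{2\pi},\\
R_j^{1/2}\sigma_j^2\to\frac\pi{\sqrt2}(e^{-a}-e^{-2a}).
\end{gather*}
By \eqref{eq:profile}, for small $a$ and all large $T,J$,
\begin{equation}\label{eq:gain}
\sigma_jA_j-B_j\ge a(c_*-2\delta),\qquad\sigma_jA_j+B_j\le C.
\end{equation}

\emph{Step 2: the curve.} Assume $m>1+\sum_j|I_j|$. We define curves $Y_j:I\to\R^m$. Let $Y_{-1}=0$ and $Y_0=\sqrt{R_{-1}-R_0}\,U_0$ for a fixed unit vector $U_0$. For $1\le j\le J$ we will set
\[
Y_j(t)=Y_{j-1}(t)-\sum_{k\in I_j}c_{jk}\psi_k(t)U_{jk},
\]
where $U_0$ and the random vectors $U_{jk}$ form an orthonormal family. Whatever these vectors are, $|Y_j(t)-Y_{j-1}(t)|^2=R_{j-1}-R_j$. Consequently, for $l\ge l'$,
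\begin{equation}\label{eq:ultra}
|Y_l(t)-Y_{l'}(s)|^2+R_l+R_{l'}=|Y_{l'}(t)-Y_{l'}(s)|^2+2R_{l'}=:\mathcal D_{l'}(t,s),
\end{equation}
and $\mathcal D_{l'}$ is deterministic.

Let $V_j$ be the orthogonal complement of $U_0$ and the vectors $U_{ik}$, $i<j$, and let $\Pi_j$ be the projection onto $V_j$. At step $j$ we reveal, for $k\in I_j$,
\[
G_{jk}=\int_I\psi_k(t)\,\Pi_j\big[\nabla_z\varphi^{R_{j-1}}(t,Y_{j-1}(t))-\nabla_z\varphi^{R_{j-2}}(t,Y_{j-2}(t))\big]dt.
\]
These are linear functionals of the noise whose coefficients depend only on what has already been revealed. Conditional laws can thus be computed by ordinary Gaussian conditioning, with the coefficients frozen.

Let $e\in V_j$ and $l,l'<j$. By \eqref{eq:cov2} and \eqref{eq:ultra}, the frozen covariance of $\partial_e\varphi^{R_l}(t,Y_l(t))$ and $\partial_{e'}\varphi^{R_{l'}}(s,Y_{l'}(s))$ is $\langle e,e'\rangle\,q_\theta(t-s,\mathcal D_{\min(l,l')})$. Taking differences in $l$ and $l'$ shows that the $G_{jk}$ are uncorrelated with all earlier observations. Given the past, they are therefore centered Gaussian vectors in $V_j$ with cross-covariances $\Sigma_j(k,k')\,\mathrm{Id}_{V_j}$, where
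\[
\Sigma_j(k,k')=\iint_{I^2}\psi_k(t)\psi_{k'}(s)\big[q_\theta(t-s,\mathcal D_{j-1})-q_\theta(t-s,\mathcal D_{j-2})\big]ds\,dt.
\]
The matrix $\Sigma_j$ is deterministic, does not depend on $m$, and tends to $\sigma_j^2\,\mathrm{Id}$ as $\theta\to0$.

Let $G_j$ be the matrix with columns $G_{jk}$. Then $G_j\Sigma_j^{-1/2}$ is a standard Gaussian matrix with columns in $V_j$. Write its polar decomposition as $U_jS_j$, and let $U_{jk}$ be the columns of $U_j$. This completes step $j$. Since $S_j^2$ is a Wishart matrix of fixed size, $S_j/\sqrt m\to\mathrm{Id}$ in $L^1$ as $m\to\infty$, and $\|S_j\|/\sqrt m$ has Gaussian tails uniformly in $m$.

\emph{Step 3: the conditional mean.} Let $\mathcal G$ be generated by all the $G_{jk}$. Given $\mathcal G$, the field is Gaussian and its variance has not increased. By \eqref{eq:cov1} and the orthogonality just proved,
\[
m^{-1/2}\,\E[\varphi(s,z)\mid\mathcal G]=\sum_{j=1}^Jz^{\top}U_j\frac{S_j}{\sqrt m}\Sigma_j^{-1/2}\beta_j(s,z).
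\]
Here, with $u_l(t,z)=|Y_l(t)-z|^2+R_l$, the vector $\beta_j$ has entries
\[
\beta_{jk}(s,z)=\int_I\psi_k(t)\big[q_\theta(t-s,u_{j-1}(t,z))-q_\theta(t-s,u_{j-2}(t,z))\big]dt.
\]
Restrict to $s\in[-\frac12,T+\frac12]$ and $|z|\le3$. For fixed $T,J$, the supremum of this normalized mean has uniformly Gaussian tails. The curves $Y_l$ have deterministic Lipschitz bounds. So, as $m\to\infty$ and $\theta\to0$, its uniform distance from
\[
M_\infty(s,z)=\sum_{j=1}^J\frac{\langle\bar U_j(s),z\rangle}{\sigma_j}\big[q(u_{j-1}(s,z))-q(u_{j-2}(s,z))\big]
\]
tends to zero in $L^1$, where $\bar U_j(s)=\sum_{k\in I_j}\psi_k(s)U_{jk}$.

We need two bounds on $M_\infty$. Note that $|\bar U_j(s)|^2=|I_j|/T_+\le CR_j^{-1/2}\le C\sigma_j^2$. Also $\bar U_j(s)\perp Y_l(s)$ for $l<j$, so \eqref{eq:q} gives $|\langle\bar U_j(s),z\rangle|\,q(u_l(s,z))\le\pi|\bar U_j(s)|$. Hence
\begin{equation}\label{eq:crude}
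|M_\infty(s,z)|\le CJ.
\end{equation}
Now suppose that $|z-Y_J(s)|\le\sqrt{R_J}$. Then $u_l(s,z)=2R_l+O(\sqrt{R_lR_J})$ and $u_l(s,z)\ge R_l$. By \eqref{eq:q}, the $j$th bracket is $\sigma_j^2(1+O(\sqrt{R_J/R_j}))$. Moreover
\[
\langle\bar U_j(s),z\rangle=-A_j+O(\sigma_j\sqrt{R_J}),\qquad\sigma_j^2\le CR_j^{-1/2}.
\]
The $j$th term of $M_\infty$ is thus $-\sigma_jA_j+O(\sqrt{R_J/R_j})$. The errors form a geometric series, so
\begin{equation}\label{eq:fine}
M_\infty(s,z)=-\sum_j\sigma_jA_j+O(1)\qquad\text{if }|z-Y_J(s)|\le\sqrt{R_J}.
\end{equation}

\emph{Step 4: the polygon.} We have $|Y_J|\le2$ and $|Y_J'|^2=2\sum_jB_j\le CJ$. Let $K=\lceil J^3e^{aJ}\rceil$, $s_i=iT/K$ and $\chi(s)=\min(1,s,T-s)$. Take the vertices $(s_i,\theta\chi(s_i)Y_J(s_i))$, $0\le i\le K$. For large $J$ and small $\theta$, the geometric hypotheses of Lemma \ref{lem:refine} hold with $w=2\theta$.

A side lying over $[1,T-1]$ has length at most $(T/K)(1+\theta^2\sum_jB_j)$. A point $(s,\theta z)$ within $8\theta/K$ of it satisfies $|z-Y_J(s)|\le CT\sqrt J/K$, which is at most $\sqrt{R_J}$ for large $J$. So \eqref{eq:fine} applies there. The other sides form a fraction at most $3/T$ of the total. They have length at most $(T/K)(1+CJ\theta^2)$, and near them we use \eqref{eq:crude}. Expanding the exponential by means of \eqref{eq:units} gives
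\[
\mathcal A\le1+\theta^2\Big(\sum_{j=1}^J(B_j-\sigma_jA_j)+C+\frac{CJ}T+o(1)\Big).
\]
Choose $T$ with $C/T\le a\delta$, and then $J$ with $C\le a\delta J$ and $\log K\le(1+\delta)aJ$. By \eqref{eq:gain}, $\mathcal A\le1-\theta^2aJ(c_*-5\delta)$ for large $m$ and small $\theta$. Lemma \ref{lem:refine} now applies with $\lambda_0=\theta^2(c_*-5\delta)/(1+\delta)$.
\end{proof}

\section{Dimension Formula}

We next show that no path does better than those of Section 3. We describe the three estimates involved and draw the conclusions, postponing the proofs of the estimates to Section 5.

For a graph $t\mapsto te+y(t)$ of small slope, the logarithm of its weighted length is close to $\xi\int h+\frac12\int|y'|^2$. Lemma \ref{lem:ptolemy} controls the increments of the first term. The following zero temperature version of Guerra's bound \cite{Gu} needs no other information about the field.

\begin{lem}\label{lem:guerra}
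Let $S$ be a finite subset of a Euclidean space $\mathcal V$, and let $A$ be a positive definite operator on $\mathcal V$. Let $H$ be a centered Gaussian process on $S$ with $\E(H(y)-H(\tilde y))^2\le2B\|y-\tilde y\|$. Then, for all $\alpha>0$ and $0<\sigma_0<\sigma_1$,
\begin{multline*}
\E\max_{y\in S}\Big(H(y)-\frac12\langle y,Ay\rangle\Big)\le\frac{\sigma_0}2\tr A^{-1}+\frac12\int_{\sigma_0}^{\sigma_1}\tr\big(A+\alpha(\sigma^2-\sigma_0^2)\big)^{-1}d\sigma\\
+\frac{\alpha B^2}2\Big(1+\log\frac{\sigma_1}{\sigma_0}\Big)+\frac{\log|S|}{2\alpha\sigma_1}.
\end{multline*}
\end{lem}

We apply it to a range of scales that is long enough for end effects to be negligible, yet short enough for $e^{\xi h}$ to stay close to $1$. From now on $x$ is below a small universal constant, and $K$ is a power of $2$ such that $\Lambda=\log K$ satisfies
\[
x^{-4/5}\le\Lambda\le2x^{-4/5}.
\]
A \emph{chain} is a sequence $p_1,\dots,p_N$ in the closed unit ball of $\R^d$ such that
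\[
N\le2K,\qquad|p_1|\le x^2,\qquad|p_{i+1}-p_i|\le(1+x^2)/K,
\]
and either $N=2K$ or $|p_N-p_1|\ge1-2x$. Every chain has $N\ge K/2$. Define
\begin{equation}\label{eq:Z}
Z=\sup_{\text{chains}}\Big(-\frac\xi N\sum_{i=1}^Nh_{1/K,x^2}(p_i)-\log\frac NK\Big).
\end{equation}

\begin{lem}\label{lem:band}
$\E Z\le c_*x^{4/3}\Lambda\,(1+Cx^{1/20})$.
\end{lem}

An arbitrary path can be cut into a tree of chains, and the contributions of the nodes of this tree average out.

\begin{lem}\label{lem:tree}
$\lambda\Lambda\le\E Z+Cx\sqrt{\Lambda\log(1/x)}$.
\end{lem}

Since $x\sqrt{\Lambda\log(1/x)}\le Cx^{1/20}\cdot x^{4/3}\Lambda$, Lemmas \ref{lem:order}, \ref{lem:lower}, \ref{lem:band} and \ref{lem:tree} together give the distance exponent.

\begin{thm}\label{thm:lambda}
There are universal $c,C,x_0>0$ such that, for all $d\ge2$ and $x=\xi\sqrt{d-1}\le x_0$,
\[
cx^{4/3}\le1-\xi Q(\xi)\le c_*x^{4/3}(1+Cx^{1/20}).
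\]
Moreover, $(1-\xi Q(\xi))/x^{4/3}\to c_*$ as $d\to\infty$ and $x\to0$, with no condition on their relative rates.
\end{thm}

\begin{thm}\label{thm:dim}
Let $\dg$ be the Hausdorff dimension of the $\gamma$-Liouville quantum gravity metric on $\R^d$, that is, of any weak $\gamma$-exponential metric.

(1) As $d\to\infty$ with $\gamma/\sqrt d\to0$,
\[
\dg=d+(c_*+o(1))\,\gamma^{4/3}d^{1/3}.
\]

(2) There are universal $c,C>0$ such that, for all $d\ge2$ and $\gamma\in(0,\sqrt{2d})$,
\[
c\,\gamma^{4/3}d^{1/3}\le\dg-d\le C\,\gamma^{4/3}d^{1/3}.
\]

(3) For each fixed $d\ge2$,
\[
\limsup_{\gamma\to0}\frac{\dg-d}{\gamma^{4/3}}\le c_*(d-1)^{2/3}d^{-1/3}.
\]
\end{thm}

\begin{proof}
The relations $\xi=\gamma/\dg$ and $Q=d/\gamma+\gamma/2$ give
\begin{equation}\label{eq:dim}
\dg-d=\frac{d\lambda+\gamma^2/2}{1-\lambda},\qquad x=\frac{\gamma\sqrt{d-1}}{\dg}.
\end{equation}
Hausdorff dimension is at least topological dimension, so $\dg\ge d$. By \eqref{eq:Q},
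\[
\dg\le d+\gamma^2/2+\gamma\sqrt{2d}\le4d.
\]
Thus $x$ is comparable to $\gamma/\sqrt d$, and $\dg/d\to1$ when $\gamma/\sqrt d\to0$. In that limit $\gamma^2=o(\gamma^{4/3}d^{1/3})$. Theorem \ref{thm:lambda} and \eqref{eq:dim} now give (1) and (3), and also (2) when $\gamma/\sqrt d$ is below a universal constant.

In the remaining range, $\gamma^{4/3}d^{1/3}$ and $\gamma^2$ are both comparable to $d$, so the upper bound in (2) follows from $\dg\le4d$. The straight segment gives $\lambda\ge-\xi^2/2$. This inequality reads $\dg+\gamma^2/(2\dg)\ge d+\gamma^2/2$, whence $\dg-d\ge\gamma^2/4$.
\end{proof}

\begin{cor}\label{cor:kpz}
Let $d\to\infty$ with $\gamma/\sqrt d\to0$. For every deterministic Borel set $X\subseteq\R^d$, almost surely
\[
\dim_\gamma X=\big(1+(c_*+o(1))(\gamma^2/d)^{2/3}\big)\dim X,
\]
where the error term is uniform in $X$.
\end{cor}

\begin{proof}
By \eqref{eq:kpz}, $\dim X=(1-\lambda-\frac12\xi^2\dim_\gamma X)\dim_\gamma X$. We have $\lambda\sim c_*(\gamma^2/d)^{2/3}$, while $\xi^2\dim_\gamma X\le\gamma^2/\dg=o(\lambda)$.
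\end{proof}

\section{Proofs of Results in Section 4}

\noindent\emph{Proof of Lemma \ref{lem:guerra}.}
Take a partition $\sigma_0=s_0<s_1<\dots<s_k=\sigma_1$. Put $\Delta_0=s_0$ and $\beta_0=0$, and for $j\ge1$ put $\Delta_j=s_j-s_{j-1}$ and $\beta_j=2\alpha s_j$. Let $\mu_j=\sum_{i\le j}\beta_i\Delta_i$. Let $z_0,\dots,z_k$ be centered Gaussian vectors in $\mathcal V$ with covariances $\Delta_j\mathrm{Id}$, independent of each other and of $H$. For $t\in[0,1]$ and $u\in\R^S$ define
\begin{align*}
\Psi_k(u)&=\beta_k^{-1}\log\sum_{y\in S}e^{\beta_ku(y)},\\
\Psi_{j-1}(u)&=\beta_j^{-1}\log\E_{z_j}\exp\big(\beta_j\Psi_j(u+\sqrt{1-t}\,\langle z_j,\cdot\rangle)\big),\qquad j=k,\dots,1.
\end{align*}
Let $\Phi(t)=\E\Psi_0(u_t)$, where
\[
u_t(y)=\sqrt t\,H(y)+\sqrt{1-t}\,\langle z_0,y\rangle-\tfrac12\langle y,Ay\rangle-\tfrac12(1-t)\mu_k\|y\|^2.
\]
The quantity to be estimated is at most $\Phi(1)$.

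Evaluate $\Psi_j$ at $u_t+\sqrt{1-t}\,\langle z_1+\dots+z_j,\cdot\rangle$. Put $\pi_j=\nabla\Psi_j$ and $W_j=e^{\beta_j(\Psi_j-\Psi_{j-1})}$. Each $\pi_j$ is a probability vector on $S$. Differentiating the definitions gives $\pi_{j-1}=\E_{z_j}W_j\pi_j$ and
\begin{align*}
\nabla^2\Psi_k&=\beta_k(\diag\pi_k-\pi_k\otimes\pi_k),\\
\nabla^2\Psi_{j-1}&=\E_{z_j}W_j\big[\nabla^2\Psi_j+\beta_j\pi_j\otimes\pi_j\big]-\beta_j\pi_{j-1}\otimes\pi_{j-1}.
\end{align*}
Let $\tilde\E$ denote expectation with density $W_1\cdots W_k$. Then $\nu_j=\tilde\E[\pi_j\otimes\pi_j]$ is a probability measure on $S^2$, and both its marginals equal $\bar\pi=\tilde\E\pi_k$. Downward induction on $l$ yields
\begin{equation}\label{eq:hess}
\tilde\E\big[\nabla^2\Psi_l+\beta_l\pi_l\otimes\pi_l\big]=\beta_k\diag\bar\pi-\sum_{j=l}^{k-1}(\beta_{j+1}-\beta_j)\nu_j.
\end{equation}
Suppose that the covariance of the Gaussian term entering at level $l$ changes at rate $\mathsf C(y,\tilde y)$. By Gaussian integration by parts, $\Phi$ then changes at half the pairing of $\mathsf C$ with \eqref{eq:hess}. This equals
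\[
\frac{\beta_l}2\int\mathsf C(y,y)\,d\bar\pi+\frac14\sum_{j=l}^{k-1}(\beta_{j+1}-\beta_j)\int\big[\mathsf C(y,y)+\mathsf C(\tilde y,\tilde y)-2\mathsf C(y,\tilde y)\big]d\nu_j.
\]
We apply this to $H$ at level $0$, and to $\mathsf C=-\Delta_l\langle y,\tilde y\rangle$ at each level $l$. The diagonal terms add up to $-\frac12\mu_k\int\|y\|^2d\bar\pi$, which cancels the derivative of the last term of $u_t$. Since $2Br-sr^2\le B^2/s$ for all $r$, we get
\[
\Phi'(t)\le\frac14\sum_{j=0}^{k-1}(\beta_{j+1}-\beta_j)\int\big[2B\|y-\tilde y\|-s_j\|y-\tilde y\|^2\big]d\nu_j\le\frac{B^2}4\sum_{j=0}^{k-1}\frac{\beta_{j+1}-\beta_j}{s_j}.
\]

At $t=0$, maximizing over all of $\mathcal V$ gives
\[
\Psi_k\le\beta_k^{-1}\log|S|+\tfrac12\langle z,(A+\mu_k)^{-1}z\rangle,\qquad z=z_0+\dots+z_k.
\]
The remaining integrals are Gaussian. For $z\in\mathcal V$,
\begin{multline*}
\beta_j^{-1}\log\E_{z_j}\exp\Big(\frac{\beta_j}2\langle z+z_j,(A+\mu_j)^{-1}(z+z_j)\rangle\Big)\\
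=\frac12\langle z,(A+\mu_{j-1})^{-1}z\rangle+\frac1{2\beta_j}\log\frac{\det(A+\mu_j)}{\det(A+\mu_{j-1})},
\end{multline*}
and the last term is at most $\frac12\Delta_j\tr(A+\mu_{j-1})^{-1}$. Therefore
\[
\Phi(0)\le\frac{\log|S|}{2\alpha\sigma_1}+\frac{\sigma_0}2\tr A^{-1}+\frac12\sum_{j=1}^k\Delta_j\tr(A+\mu_{j-1})^{-1}.
\]
Add the bound on $\Phi'$ and let the mesh of the partition tend to zero. $\square$

\medskip
\noindent\emph{Proof of Lemma \ref{lem:band}.}
Write $h=h_{1/K,x^2}$, and note that $\xi\sqrt d\le2x$. By \eqref{eq:dudley} and \eqref{eq:borell}, there is an event of probability at least $1-Ce^{-\Lambda}$ on which
\begin{equation}\label{eq:good}
\xi\sup_{|z|\le4}|h(z)|\le Cx\Lambda\le Cx^{1/5},\qquad\xi\sup_{|z|\le4}|\nabla h(z)|\le Cx\sqrt\Lambda\,K.
\end{equation}
Since $Z\le1+\xi\sup_{|z|\le1}|h|$, the complement of this event contributes at most $Ce^{-\Lambda/2}$ to $\E Z$. Assume \eqref{eq:good}, and consider a chain whose value in \eqref{eq:Z} is positive. It must have $N<2K$.

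\emph{Step 1: from a chain to a graph.} Fix an $x$-net $\mathcal N$ of the unit sphere with $|\mathcal N|\le(3/x)^d$. Choose $e\in\mathcal N$ with $\langle e,p_N-p_1\rangle\ge1-3x$. Let $b=(1+x^2)/K$ and $L=(N-1)b$, and let $P:[0,L]\to\R^d$ interpolate linearly between the values $P((i-1)b)=p_i$. Then $|P'|\le1$. Define the excess length
\[
\Delta=\int_0^L(1-\langle e,P'\rangle)\,dt\ge\frac12\int_0^L|P'-e|^2dt.
\]
We have $|L-1-\Delta|\le3x$ and $N/K\ge L/(1+x^2)$. As the value of the chain is positive, \eqref{eq:good} forces $\Delta\le Cx^{1/5}$. Thus
\begin{equation}\label{eq:cost}
\log(N/K)\ge(1-Cx^{1/5})\Delta-Cx.
\end{equation}

Put $\eta=x^{1/20}$. Let $\mathcal B$ be the union of the relatively open intervals of $[0,L]$ on which the average of $|P'-e|^2$ exceeds $\eta^2$. The one dimensional maximal inequality gives $|\mathcal B|\le4\Delta/\eta^2\le Cx^{1/10}$. Define a continuous curve $\tilde P$ as follows. It equals $P$ outside $\mathcal B$, is affine on each component of $\mathcal B$ with both endpoints outside $\mathcal B$, and has velocity $e$ on the at most two other components. Then
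\[
|\tilde P'|\le1,\qquad|\tilde P'-e|\le\eta,\qquad\int_0^L(1-\langle e,\tilde P'\rangle)\,dt\le\Delta,\qquad|\tilde P-P|\le2|\mathcal B|.
\]
So $\tilde P$ is a graph $\tau\mapsto\tau e+y(\tau)$, with $y\in e^\perp$, over an interval whose endpoints are within $C(x+|\mathcal B|)$ of $0$ and $1$. Extend $y$ by constants. Writing $\|\cdot\|$ for the norm of $L^2[0,1]$, we have $|y|\le2$ and $\|y'\|^2\le2\Delta/(1-\eta)\le1$.

Put $H_e(y)=-\xi\int_0^1h(\tau e+y(\tau))\,d\tau$. We compare this with the first term in \eqref{eq:Z}. Replacing the average over the $p_i$ by the average over $P$ costs at most $Cx\sqrt\Lambda$, by \eqref{eq:good}. We then drop the factor $1/L$, replace $P$ by $\tilde P$, change variables from $t$ to $\tau$, and adjust the endpoints. Together these cost at most
\[
Cx^{1/5}(x+\Delta+|\mathcal B|)\le Cx^{1/10}\Delta+Cx.
\]
With \eqref{eq:cost}, the value of the chain is at most
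\begin{equation}\label{eq:graph}
H_e(y)-\frac\kappa2\|y'\|^2+Cx\sqrt\Lambda,\qquad\kappa=1-Cx^{1/20}.
\end{equation}

\emph{Step 2: a finite set of graphs.} Let $\mathcal V\subset L^2([0,1];e^\perp)$ be spanned by the functions $\cos(\pi k\tau)v$ with $0\le k\le K$ and $v\in e^\perp$. Projecting $y$ onto $\mathcal V$ increases neither $\|y\|$ nor $\|y'\|$, and moves $y$ by at most $1/K$ in $L^2$. Let $S_e$ be a $1/K$-net of $\{y\in\mathcal V:\|y\|\le2,\ \|y'\|\le1\}$ for the norm $\|y\|+\|y'\|$, with $\log|S_e|\le CmK\Lambda$. All these graphs lie in the ball of radius $4$. By \eqref{eq:good}, we may take $y\in S_e$ in \eqref{eq:graph} after increasing the constant in its last term. Hence, on the event \eqref{eq:good},
\[
Z\le\max_{e\in\mathcal N}X_e^++Cx\sqrt\Lambda,\qquad X_e=\max_{y\in S_e}\Big(H_e(y)-\frac\kappa2\|y'\|^2\Big).
\]
The variance of $H_e(y)$ is at most $\xi^2\Lambda$. By \eqref{eq:borell} and the bound on $|\mathcal N|$,
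\begin{equation}\label{eq:EZ}
\E Z\le\max_e(\E X_e)^++Cx\sqrt{\Lambda\log(1/x)}.
\end{equation}

\emph{Step 3: interpolation.} By Lemma \ref{lem:ptolemy}, $H_e$ satisfies the hypothesis of Lemma \ref{lem:guerra} with $B=\pi\xi^2$. Choose
\[
A=-\kappa\,\partial_\tau^2+\theta^2,\qquad\alpha=\Big(\frac m{4B^2}\Big)^{2/3},\qquad\sigma_0=\frac\theta{\sqrt\alpha},\qquad\sigma_1=\frac{K\Lambda}{\sqrt\alpha}.
\]
The term $\theta^2$ in $A$ changes the maximum by at most $2\theta^2$. We have
\[
\frac m{4\sqrt\alpha}=\alpha B^2=\Big(\frac\pi4\Big)^{2/3}\theta^2=\frac23c_*\theta^2
\]
and
\[
\tr\big(A+\alpha(\sigma^2-\sigma_0^2)\big)^{-1}=m\sum_{k=0}^K\frac1{\kappa\pi^2k^2+\alpha\sigma^2}\le\frac m{\alpha\sigma^2}+\frac m{2\sigma\sqrt{\kappa\alpha}}.
\]
Also $m/(\alpha\sigma_0)\le C\theta$ and $\log|S_e|/(\alpha\sigma_1)\le C\theta^2$. Lemma \ref{lem:guerra} therefore gives
\[
\E X_e\le\Big(\frac m{4\sqrt{\kappa\alpha}}+\frac{\alpha B^2}2\Big)\log\frac{\sigma_1}{\sigma_0}+C\theta\le\frac{c_*\theta^2}{\sqrt\kappa}\big(\Lambda+C\log(1/x)\big)+C\theta.
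\]
Insert this in \eqref{eq:EZ}. The main term $\theta^2\Lambda$ has order $x^{8/15}$, and every error is at most $Cx^{1/20}$ times this. $\square$

\medskip
\noindent\emph{Proof of Lemma \ref{lem:tree}.}
Let $\ell_j=K^{-j}$ and $\epsilon=\ell_n$. Decompose
\[
h_{\epsilon,1}=h^*+\sum_{j=0}^{n-1}h_j,\qquad h_j=h_{\ell_{j+1},\,x^2\ell_j},\qquad h^*=\sum_{j=0}^{n-1}h_{x^2\ell_j,\,\ell_j}.
\]
Let $\mathcal N_j$ be a maximal $x^2\ell_j$-separated subset of $\R^d$ containing $0$. A ball of radius $\rho\ge x^2\ell_j$ contains at most $(3\rho/x^2\ell_j)^d$ of its points. We write $B(z,r)$ and $\bar B(z,r)$ for open and closed balls.

\emph{Step 1: the tree of a path.} To a path $P$ from $0$ to $e_1$ we attach an ordered tree with levels $0,\dots,n$. A node $v$ of level $j$ has a center $z_v\in\mathcal N_j$, a compact region $U_v\subseteq\bar B(z_v,(1-x)\ell_j)$, and a subarc $P_v\subseteq U_v$. The arc starts within $x^2\ell_j$ of $z_v$ and ends at distance $(1-x)\ell_j$ from it. The root has center $0$ and region $\bar B(0,1-x)$, and its arc is $P$ stopped on reaching the boundary of that region.

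Let $v$ have level $j<n$, put $\ell=\ell_{j+1}$, and let $t_1$ be the initial time of $P_v$. Given $t_i$, let $p_i=P(t_i)$, and choose $z_i\in\mathcal N_{j+1}$ within $x^2\ell$ of $p_i$. If $i=2K+1$, or if $P_v$ ends in $\bar B(z_i,\ell)$, we stop and put $N_v=i-1$. Otherwise $t_{i+1}$ is the last time at which $P_v$ lies in $\bar B(z_i,\ell)$. In this case $v$ receives an $i$th child, with center $z_i$ and region
\[
\big(U_v\cap\bar B(z_i,(1-x)\ell)\big)\setminus\bigcup_{k<i}B(z_k,\ell).
\]
Its arc runs from time $t_i$ to the next exit from $B(z_i,(1-x)\ell)$. The arc lies in the region because the times $t_k$ are last exit times.

The arcs of distinct siblings occupy disjoint time intervals, and their regions are at distance at least $x\ell$. We have $|p_{i+1}-p_i|\le(1+x^2)\ell$. If $N_v<2K$, then $P_v$ ends within $3\ell$ of $p_{N_v}$. Hence the points $(p_i-z_v)/\ell_j$, $1\le i\le N_v$, form a chain. Let $Z_v$ be the supremum of
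\[
-\frac\xi N\sum_{i=1}^Nh_j(p_i)-\log\frac NK
\]
over all sequences in $U_v$ that become chains under this rescaling. For a deterministic center and region, scaling gives $\E Z_v\le\E Z$.

\emph{Step 2: a union bound.} Call a set $\mathcal T$ of nodes of levels below $n$ \emph{full} if it contains the root and is closed under taking parents and siblings. Its shape and centers determine its regions. We count the full sets with $k$ nodes that can arise from any path. There are at most $4^k$ shapes. The center of a younger sibling has at most $(6/x^2)^d$ possible positions, given the preceding one. The center of an eldest child has at most $(6K)^d\le e^{dK/2}$ positions, given its parent, and each family has at least $K/2$ members. The total number is thus at most $\exp(Ckd\log(1/x))$.

Fix one such set. Suppose that $v\ne v'$ have level $j$ and that their last common ancestor has level $j-g$. Then $U_v$ and $U_{v'}$ are at distance at least $xK^{g-1}\ell_j$. The covariance of $h_j$ between them is therefore at most $\Lambda\exp(-x^{-2}K^{2g-2})$. For a given $v$ there are at most $(2K)^g$ such $v'$, and
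\[
\sum_{g\ge1}(2K)^g\exp(-x^{-2}K^{2g-2})\le1.
\]
Different levels use independent fields. It follows that $\sum_{v\in\mathcal T}Z_v$ is a supremum of Gaussian variables with variances at most $2k\xi^2\Lambda$. Apply \eqref{eq:borell} and sum over all full sets. With probability at least $7/8$,
\begin{equation}\label{eq:animal}
\sum_{v\in\mathcal T}Z_v\le|\mathcal T|\big(\E Z+Cx\sqrt{\Lambda\log(1/x)}\big)\qquad\text{for every full }\mathcal T.
\end{equation}

\emph{Step 3: the remaining scales.} For $|p|\le1$ let $F(p)$ be the supremum of
\[
\Big|h^*(q)+\sum_{j<n}\big(h_j(q)-h_j(q_j)\big)\Big|
\]
over $|q-p|\le\epsilon$ and $|q_j-p|\le3\ell_{j+1}$. The Gaussian variables involved have variance at most $Cn\log(1/x)$. Applying \eqref{eq:dudley} to each summand gives $\E F(p)\le Cn\sqrt{d\log(1/x)}$. Take an $\epsilon$-net of the unit ball with at most $(3/\epsilon)^d$ points. By \eqref{eq:borell}, with probability at least $7/8$, all points $p$ of the net satisfy
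\begin{equation}\label{eq:rest}
\xi F(p)\le Cnx\sqrt{\Lambda\log(1/x)}.
\end{equation}

\emph{Step 4: conclusion.} Assume \eqref{eq:animal} and \eqref{eq:rest}, and let $P$ be any path from $0$ to $e_1$. Give the root weight $1$, and give each child of $v$ the weight $w_v/N_v$, where $w_v$ is the weight of $v$. The weights at each level sum to $1$. For a leaf $u$, let $q_u$ minimize $h_{\epsilon,1}$ on $P_u$. This arc has Euclidean length at least $\epsilon/2$, so Jensen's inequality gives
\[
\log\int_Pe^{\xi h_{\epsilon,1}}|dz|\ge\sum_uw_u\Big(\xi h_{\epsilon,1}(q_u)+\log\frac\epsilon{w_u}\Big)-\log2.
\]
Here $\log(\epsilon/w_u)$ is the sum of $\log(N_v/K)$ over the strict ancestors $v$ of $u$. Let $q_{u,j}$ be the starting point of the arc of the level $j+1$ ancestor of $u$ (of $u$ itself if $j=n-1$). It lies within $2\ell_{j+1}$ of $q_u$. By \eqref{eq:rest}, we may replace $h_{\epsilon,1}(q_u)$ by $\sum_jh_j(q_{u,j})$. Regrouping by nodes, the right side is at least
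\[
-\sum_vw_vZ_v-Cnx\sqrt{\Lambda\log(1/x)}-\log2,
\]
where $v$ ranges over levels below $n$. For $0<\tau<1$ the set $\mathcal T_\tau=\{v:w_v>\tau\}$ is full, and $\int_0^1|\mathcal T_\tau|\,d\tau=n$. Integrating \eqref{eq:animal} over $\tau$ bounds $\sum_vw_vZ_v$. Thus, with probability at least $3/4$,
\[
\log D_\epsilon\ge-n\big(\E Z+Cx\sqrt{\Lambda\log(1/x)}\big)-\log2.
\]
Since $\log\epsilon=-n\Lambda$ and $n$ is arbitrary, Lemma \ref{lem:kernel} completes the proof. $\square$

\section{Possible Generalizations}

\subsection*{Coupling of order $\sqrt d$:}
When $\gamma/\sqrt d$ stays bounded away from zero, Theorem \ref{thm:dim} determines $\dg-d$ only up to constants. We expect $\dg/d$ to converge to a function of $\gamma/\sqrt d$ given by a variational problem of Parisi type, but we have not proved this. In that regime the optimal paths should be far from straight at every scale. Lemma \ref{lem:ptolemy} then no longer captures the covariance, which also depends on the distances between points of the same path.

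\subsection*{Fixed dimension:}
Theorem \ref{thm:dim}(3) gives an explicit upper constant in every dimension, and part (1) shows that it is asymptotically sharp as $d\to\infty$. We do not expect it to be sharp for $d=4$. The construction in Lemma \ref{lem:lower} needs many orthogonal directions, and only three are available there.

\section{Appendix}

\noindent\emph{Proof of Lemma \ref{lem:kernel}.}
Here constants may depend on $d$ and on the kernel. Our field $h_{\epsilon,1}$ and the field of \cite{DGZ} both have covariances of the form $\int_\epsilon^1k_i((z-z')/r)\,dr/r$, $i=1,2$. Each $k_i$ is the Fourier transform of a radial probability density in the Schwartz class. Let $F_i(s)$ be the mass that this density gives to the ball of radius $s$. The spectral density of the $i$th field is then
\[
f_i(\zeta)=|\mathbb S^{d-1}|^{-1}|\zeta|^{-d}\big(F_i(|\zeta|)-F_i(\epsilon|\zeta|)\big).
\]
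Construct both fields from one white noise in Fourier space. Their difference has spectral density $(\sqrt{f_1}-\sqrt{f_2})^2\le|f_1-f_2|$. The function $F_1-F_2$ is $O(s^d)$ at zero and decays rapidly at infinity. Hence
\[
\int|f_1-f_2|\,d\zeta\le C,\qquad\int|\zeta|^2|f_1-f_2|\,d\zeta\le C\epsilon^{-2}.
\]
By \eqref{eq:dudley}, the supremum over $(-2,2)^d$ of the modulus of the difference has expectation $O(\sqrt{\log(1/\epsilon)})$. The ratio of the two distances is therefore $\epsilon^{o(1)}$ with probability tending to one. Both assertions follow by comparison with the median in \cite{DGZ}. $\square$

\medskip
\noindent\emph{Proof of \eqref{eq:profile}.}
Put $b=(\sqrt2\,\pi)^{1/2}$ and $\mu=(\pi^2/128)^{1/3}$, so that $b^2=16\mu^{3/2}$ and $3\mu=c_*$. For $f_0(\omega)=b/(2(\omega^2+\mu))$ we compute
\[
\int f_0^2\frac{d\omega}{2\pi}=\frac{b^2}{16\mu^{3/2}}=1,\qquad b\int f_0\frac{d\omega}{2\pi}=\frac{b^2}{4\sqrt\mu}=4\mu,\qquad\int\omega^2f_0^2\frac{d\omega}{2\pi}=\frac{b^2}{16\sqrt\mu}=\mu.
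\]
The functional in \eqref{eq:profile} thus equals $c_*$ at $f_0$. Multiply $f_0$ by an even continuous cutoff equal to $1$ on a large interval, and renormalize. $\square$

\end{document}
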